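# Robust Hamiltonian Learning at Every Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider learning a quantum Hamiltonian from copies of a state that is only $\varepsilon$-close in trace distance to its Gibbs state. Existing efficient algorithms control each coefficient separately, so their Euclidean error in this setting grows with the size of the system. Size-independent guarantees are known for product states and for classical Ising models at high temperature.

We show that neither commutativity nor high temperature is needed. For finite-range Hamiltonians with $m$ terms on a $D$-dimensional lattice, at any fixed temperature, we estimate the coefficient vector to Euclidean error $O(\varepsilon\log^{D+1}(1/\varepsilon))$. The algorithm runs in polynomial time and measures $\tilde O(m/\varepsilon^2)$ copies, one at a time. Both bounds are optimal up to logarithmic factors. As a consequence, we obtain efficient agnostic tomography with trace distance error $\tilde O(\varepsilon)$ for spin chains at every temperature, and for lattices of any dimension at high temperature.

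We build on the idea of Novikov, Steurer and Tiegel of filtering a well-behaved transformation of the data that depends on the current estimate. Their transformation exploits the symmetry of the noise. Ours exploits the Kubo–Martin–Schwinger (KMS) symmetry of thermal states, and it concentrates even when the state has long-range order.

## 1 Introduction

Hamiltonian learning asks for the interactions of a many-body system, given copies of its thermal state. The problem is by now well understood when the copies are perfect. Polynomially many copies suffice at any temperature [AAKS21], optimal algorithms exist at high temperature [HKT22], and polynomial-time algorithms exist at every fixed temperature [BLMT24, CAN25].

Suppose, however, that the preparation fails with probability $\varepsilon$ and then produces an arbitrary state. If the Hamiltonian is zero and a failure produces $|0\cdots0\rangle$, each of the $n$ qubits acquires magnetization $\varepsilon$. Matching these magnetizations by external fields gives Euclidean error about $\varepsilon\sqrt n$. Once $n\gg1/\varepsilon^2$, the fitted state is almost perfectly distinguishable from the true one.

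Robust statistics has developed tools that remove such dimension factors [DKK+16]. Arulandu, Diakonikolas, Kane and Li [ADKL25] used them to learn product mixed states. They identify efficient agnostic tomography of mixed states as a central open problem, with thermal states as the leading example. For interacting systems, the standard tools meet a basic obstacle. They need statistics of bounded covariance, whereas at low temperature the covariance of the local observables can have eigenvalues of order $n$. This leads to the following question.

> *Can an interacting quantum Hamiltonian be learned efficiently from a corrupted Gibbs state, with an error that does not depend on the size of the system?*

We show that the answer is yes for lattice Hamiltonians, at every fixed temperature and with a nearly optimal error.

### 1.1 Problem Set-Up and Results

**Definition 1.1.** A state $\sigma$ is an *$\varepsilon$-corruption* of a state $\rho$ if $\frac12\|\sigma-\rho\|_1\le\varepsilon$. A list of points is an $\varepsilon$-corruption of another list if they differ in at most an $\varepsilon$-fraction of the positions.

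**Definition 1.2 (Lattice Hamiltonians).** Fix integers $D,R\ge1$ and a number $\beta>0$. Place $n$ qubits at distinct points of $\mathbb Z^D$. Let $P_1,\dots,P_m$ be known, distinct, non-identity Pauli strings whose supports have $\ell_\infty$-diameter at most $R$ and cover all qubits. For $\theta\in\mathbb R^m$ let
$$H_\theta=\sum_a\theta_aP_a,\qquad \rho_\theta=e^{-H_\theta}/\operatorname{Tr}e^{-H_\theta}.$$
The admissible parameters are $\mathcal K=[-\beta,\beta]^m$.

The inverse temperature is thus absorbed into $\theta$. The list may contain all Pauli strings of range $R$, and $m$ is always of order $n$. Throughout, constants depend only on $D$, $R$ and $\beta$.

**Results.** Our main theorem makes no assumption on the correlations in the Gibbs state.

**Theorem 1.3.** *Let $\varepsilon>0$ be at most a small enough constant, let $\theta^*\in\mathcal K$, and let $\sigma$ be an $\varepsilon$-corruption of $\rho_{\theta^*}$. There is a quantum algorithm that, given $\varepsilon$ and $O(m\log^2(m/\varepsilon)/\varepsilon^2)$ copies of $\sigma$, runs in time $\operatorname{poly}(m/\varepsilon)$ and outputs $\hat\theta\in\mathcal K$ such that, with probability at least $0.99$,*
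$$\|\hat\theta-\theta^*\|_2\le O\big(\varepsilon\log^{D+1}(1/\varepsilon)\big).$$
*Each copy is measured separately, on disjoint regions of diameter $O(\log(m/\varepsilon))$.*

Error $\Omega(\varepsilon)$ is unavoidable already for one qubit. Efficient statistical query algorithms must lose a further factor $\sqrt{\log(1/\varepsilon)}$ even on classical product distributions [DKS22]. Euclidean error $\varepsilon$ requires $\Omega(m/\varepsilon^2)$ copies even without corruption [HKT22].

To pass from the coefficients to the state, say that $\theta$ has *susceptibility* at most $\Gamma$ if $H_v$ has variance at most $\Gamma$ in $\rho_\theta$ for every unit vector $v$.

**Theorem 1.4.** *In the setting of Theorem 1.3, suppose that every $\theta\in\mathcal K$ with $\|\theta-\theta^*\|_2\le1$ has susceptibility at most $\Gamma$. Then, with probability at least $0.99$,*
$$\tfrac12\|\rho_{\hat\theta}-\sigma\|_1\le\varepsilon+O\big(\sqrt\Gamma\,\varepsilon\log^{D+1}(1/\varepsilon)\big).$$
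*The hypothesis holds with $\Gamma=O(1)$ if $D=1$, and also if $\beta$ is below a threshold depending on $D$ and $R$.*

**Previous Algorithms and Possible Extensions.** To our knowledge, no efficient algorithm with size-independent error was known for non-commuting interacting spin systems, even in one dimension or at high temperature. Hypothesis selection [BO21] achieves trace distance $O(\varepsilon)$ in exponential time. The algorithms of [HKT22, BLMT24, CAN25] give coordinatewise guarantees, which lose a factor $\sqrt m$ in Euclidean norm.

Our results have limitations. The constants grow faster than exponentially in $\beta$, and we have not optimized them. We use the polynomial volume growth of the lattice, so expander graphs are not covered. Some hypothesis like that of Theorem 1.4 is needed to deduce closeness of states from closeness of coefficients, because a tiny field can select one of two coexisting phases. Finally, [ADKL25] allows arbitrarily large fields, so its result is not a special case of ours.

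### 1.2 Related Work

Efficient agnostic tomography was first developed for pure states, such as stabilizer states [CGYZ25] and product states [BBK+25]. For classical Ising models, [DKSS21] obtains error $O(\varepsilon\log(1/\varepsilon))$ under Dobrushin's condition.

Our starting point is the work of Novikov, Steurer and Tiegel [NST23] on location estimation without moments. Using robust mean estimation inside an iterative method goes back to [PSBR20, DKK+19].

**Other Results on Thermal States and the KMS Condition.** Several ingredients of Section 4 are adapted from earlier work. Our observables are modelled on the detailed-balanced Lindbladians of [CKG23] and their Dirichlet forms (see [CR25]). Lemma 4.2 is a variant of the identity between entropy production and Fisher information in [BCV25], which extends [CM17]. Identifying a Hamiltonian from violations of the KMS condition, through its commutators with single-qubit operators, is the approach of [BLMT24, CAN25]. Versions of Lemma 4.3 appear in [AAKS21, CAN25], and our proof uses the energy–entropy inequality [AS77]. We prove the forms that we need.

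Our main new ingredient is a single-copy measurement of all these observables whose outcome concentrates, in every direction and at every temperature, at a rate independent of $m$.

## 2 Techniques

**Filtering after a transformation.** The filter estimates the mean of a distribution with covariance $O(I)$ up to error $O(\sqrt\varepsilon)$. Symmetric noise need not have a covariance, so [NST23] applies the filter to the gradient of a Huber loss at the current estimate. This works for three reasons:

1. At the true parameter, symmetry makes the transformed data centered and well concentrated.
2. The transformation is Lipschitz in the parameter. At distance $\Delta$ from the truth, the filter therefore errs by $O(\sqrt\varepsilon(1+\Delta))$.
3. By strong convexity, the mean of the transformed data has a component $\Omega(\Delta)$ along the direction to the truth.

The signal exceeds the error until $\Delta=O(\sqrt\varepsilon)$. We construct observables $S_1(\theta),\dots,S_m(\theta)$ with the same three properties.

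**The symmetry of a thermal state.** If $\rho B_-=B_+\rho$, then for all operators $X$ and $Y$,
$$\operatorname{Tr}\rho\,(B_-X-XB_+)\,Y=\operatorname{Tr}\rho\,X\,[Y,B_+].$$
Hence $B_-X-XB_+$ has mean zero, and it is uncorrelated with every $Y$ that commutes with $B_+$. Smoothing in time makes $B_\pm$ almost local. This gives observables whose correlations decay exponentially, whatever the correlations of $\rho$ are. For a suitable $X$, their mean under a different Gibbs state points towards the parameter of that state. They need not be the gradient of any loss.

**Measuring all observables at once.** The $S_a(\theta)$ do not commute and are not strictly local. We split each into local layers and measure a random family of layers with disjoint supports. A single layer does not have the symmetry above. Thus a global random choice, such as one radius for the whole lattice, could bring back a variance of order $m$. We instead choose the layers by independent local coins. Distant choices are then nearly independent, and averaging over the coins near $a$ reassembles $S_a(\theta)$.

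### 2.1 Nearly optimal error

To improve on $\sqrt\varepsilon$, the filter needs light tails and an accurate estimate of the covariance. At the true parameter, a mixed moment of the outcomes is small as soon as one index is far from the others. This bounds all moments. It also shows that the covariance is essentially a band matrix, which can be estimated entry by entry. Away from the true parameter, we transfer the tail bound using a smooth version of Huber's clipping function, which is Lipschitz on operators.

## 3 Preliminaries

**Notation.** We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix. The positive constants $c,C$ may change from line to line, and $x\lesssim y$ means $x\le Cy$. We set $\rho^*=\rho_{\theta^*}$ and $L=\log(1/\varepsilon)$. We ignore rounding errors in classical arithmetic.

Let $\mathcal B$ be the set of the $3n$ single-qubit Pauli operators. Locate each $B\in\mathcal B$ at its qubit, and each term $a$ at a fixed site of its support. Let $d(\cdot,\cdot)$ be the $\ell_\infty$-distance. A ball of radius $r$ contains $O((1+r)^D)$ terms and qubits. Consequently, a matrix whose entries are bounded by $e^{-d(\cdot,\cdot)/\ell}$ has absolute row sums, absolute column sums and operator norm $O((1+\ell)^D)$. We refer to this as the *Schur test*.

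When $\theta\in\mathcal K$ is understood, we write $X(u)=e^{iuH_\theta}Xe^{-iuH_\theta}$.

**Fact 3.1 (Lieb–Robinson bound [LR72, HK06]).** *If the support of $X$ has diameter at most $R$ and is at distance $\ell$ from the support of $Y$, then $\|[X(u),Y]\|\lesssim\|X\|\|Y\|\min\{1,e^{C|u|-\ell}\}$.*

**Stability and Filtering.** For $\zeta\ge\varepsilon$, a finite list in $\mathbb R^m$ is *$(\varepsilon,\zeta)$-stable* about $\mu$ if every sublist containing at least a $(1-\varepsilon)$-fraction of its points satisfies
$$\|\operatorname{avg}(y-\mu)\|\le\zeta,\qquad\|\operatorname{avg}(y-\mu)(y-\mu)^\top-I\|\le\zeta^2/\varepsilon.$$

**Fact 3.2 (see [DKP20]).** *There are an absolute constant $C$ and a polynomial-time algorithm that, given a small enough $\varepsilon$ and an $\varepsilon$-corruption of a list that is $(C\varepsilon,\zeta)$-stable about $\mu$, finds $\mu$ up to error $O(\zeta)$.*

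## 4 Proof of Identifiability based on Transformed Observables

In this section we define the transformed observables and show that their mean points towards $\theta^*$.

Fix $\theta\in\mathcal K$. For $B\in\mathcal B$ write $B(u)=\sum_\omega e^{i\omega u}B_\omega$, where the sum is finite and $[H_\theta,B_\omega]=\omega B_\omega$. Let $\tau\le1/4$ be a positive constant, to be chosen below. Let $\varphi$ be the density of $N(0,\tau^2)$, extended to an entire function. For $z\in\mathbb C$ put
$$\tilde B(z)=\int_{\mathbb R}\varphi(u-z)B(u)\,du=\sum_\omega e^{i\omega z-\tau^2\omega^2/2}B_\omega .$$
Since $B_\omega^\dagger=B_{-\omega}$ and $\rho_\theta B_\omega=e^{-\omega}B_\omega\rho_\theta$, we have
$$\tilde B(z)^\dagger=\tilde B(\bar z),\qquad\rho_\theta\tilde B(z)=\tilde B(z+i)\rho_\theta.\tag{4.1}$$
With $g(t)=1/\cosh(\pi t)$, define
$$S_{a,B}(\theta)=\int_{\mathbb R}g(t)\Big(\tilde B(t-\tfrac i2)\,[P_a,\tilde B(t)]-[P_a,\tilde B(t)]\,\tilde B(t+\tfrac i2)\Big)dt .$$
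These operators are Hermitian by (4.1). Finally, let
$$S_a(\theta)=\sum_{B\in\mathcal B}S_{a,B}(\theta),\qquad\mu_a(\theta)=\operatorname{Tr}\rho^*S_a(\theta).$$

**Theorem 4.1.** *If $\tau$ is a small enough constant, then for all $\theta,\theta^*\in\mathcal K$,*
$$\langle\mu(\theta),\theta^*-\theta\rangle\ge c\,\|\theta^*-\theta\|^2 .$$

Work in an eigenbasis of $H_{\theta^*}$, with energies $E_j$ and Gibbs weights $w_j$. For $|s|\le1/2$ define the norm
$$\|X\|_{(s)}^2=\sum_{j,k}w_j^{1/2-s}w_k^{1/2+s}|X_{jk}|^2 .$$
By the weighted AM–GM inequality,
$$\|X\|_{(s)}^2\le(\tfrac12-s)\operatorname{Tr}\rho^*XX^\dagger+(\tfrac12+s)\operatorname{Tr}\rho^*X^\dagger X\le\|X\|^2.\tag{4.2}$$
Let $V=H_{\theta^*}-H_\theta$. The theorem rests on two lemmas.

**Lemma 4.2.** *We have*
$$\langle\mu(\theta),\theta^*-\theta\rangle=\sum_{B\in\mathcal B}\int_{-1/2}^{1/2}\int_{\mathbb R}\operatorname{Re}g(t+\tfrac{is}2)\;\big\|[V,\tilde B(t+\tfrac{is}2)]\big\|_{(s)}^2\,dt\,ds .$$

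**Lemma 4.3.** *There is a constant $c_0>0$ such that $\|X\|_{(s)}\ge c_0\|X\|$ for all $|s|\le1/2$ and all $X$ supported in a ball of radius $R$.*

We first deduce the theorem.

*Proof of Theorem 4.1.* The constants in this proof do not depend on $\tau$. Let $x=\theta^*-\theta$.

We have $[V,B]=2\sum_ax_aP_aB$, where the sum runs over the terms that anticommute with $B$. The $P_aB$ are distinct Pauli strings up to phases, and the operator norm dominates the normalized Frobenius norm. Every $P_a$ anticommutes with some $B$, so $\sum_B\|[V,B]\|^2\ge4\|x\|^2$. Each $[V,B]$ is supported in a ball of radius $R$. By Lemma 4.3,
$$\Big(\sum_B\|[V,B]\|_{(s)}^2\Big)^{1/2}\ge2c_0\|x\|.$$

Now let $z=t+is/2$ with $|s|,|t|\le\tau$. The derivative of $B(u)$ is $i[H_\theta,B](u)$, and $[H_\theta,B]$ is a sum of $O(1)$ bounded terms of range $R$ near $B$. Fact 3.1 therefore gives
$$\|[P_a,B(u)-B]\|\lesssim|u|\,e^{C|u|-d(a,B)}.$$
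Since $\int\varphi(u-z)\,du=1$ and $|\varphi(u-z)|\le2\varphi(u-t)$, it follows that $\|[P_a,\tilde B(z)-B]\|\lesssim\tau e^{-d(a,B)}$. By the Schur test,
$$\Big(\sum_B\|[V,\tilde B(z)-B]\|^2\Big)^{1/2}\le C\tau\|x\|.$$
Choose $\tau\le c_0/C$. Then (4.2) and the triangle inequality give $\sum_B\|[V,\tilde B(z)]\|_{(s)}^2\ge c_0^2\|x\|^2$.

Finally, for all real $t$ and $|s|\le1/2$,
$$\operatorname{Re}g(t+\tfrac{is}2)=\frac{\cosh(\pi t)\cos(\pi s/2)}{\cosh^2(\pi t)-\sin^2(\pi s/2)}\ge\frac{\cos(\pi s/2)}{\cosh(\pi t)}>0 .$$
This is at least $1/2$ on the square $|s|,|t|\le\tau$. Restricting the integral in Lemma 4.2 to that square gives the lower bound $2\tau^2c_0^2\|x\|^2$. ∎

From now on $\tau$ is fixed. It remains to prove the lemmas.

*Proof of Lemma 4.2.* Fix $B$ and let $X_z=[V,\tilde B(z)]$. By linearity and (4.1), the contribution of $B$ to the left-hand side is $\int g(t)F(t)\,dt$, where
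$$F(t)=\operatorname{Tr}\rho^*\big(\tilde B(t+\tfrac i2)^\dagger X_t-X_t\tilde B(t-\tfrac i2)^\dagger\big).$$
For a matrix position $(j,k)$ put
$$\nu=E_j-E_k,\qquad b_\omega=e^{-\tau^2\omega^2/2}(B_\omega)_{jk},\qquad y_\omega=(\nu-\omega)b_\omega.$$
Since $[V,B_\omega]=[H_{\theta^*},B_\omega]-\omega B_\omega$, we have $(X_z)_{jk}=\sum_\omega e^{i\omega z}y_\omega$. Hence
$$F(t)=\sum_{j,k}\sum_{\omega,\omega'}\big(w_ke^{-\omega/2}-w_je^{\omega/2}\big)\,e^{i(\omega'-\omega)t}\,\bar b_\omega y_{\omega'} .$$
Because $w_k/w_j=e^\nu$,
$$w_ke^{-\omega/2}-w_je^{\omega/2}=2\sqrt{w_jw_k}\,\sinh\frac{\nu-\omega}2=(\nu-\omega)\int_{-1/2}^{1/2}w_j^{1/2-s}w_k^{1/2+s}e^{-s\omega}\,ds .$$
Thus $F(t)=\int_{-1/2}^{1/2}F_s(t)\,ds$, where
$$F_s(t)=\sum_{j,k}w_j^{1/2-s}w_k^{1/2+s}\sum_{\omega,\omega'}e^{-s\omega}e^{i(\omega'-\omega)t}\,\bar y_\omega y_{\omega'} .$$
The function $F_s$ is entire and bounded on horizontal strips. Substitution shows that $F_s(t+is/2)=\|X_{t+is/2}\|_{(s)}^2$ for real $t$.

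On the strip $|\operatorname{Im}z|\le1/4$, the function $g$ is analytic and decays exponentially. We may therefore move the contour in $\int gF_s$ to $\mathbb R+is/2$. Taking real parts and summing over $B$ proves the lemma. ∎

*Proof of Lemma 4.3.* Let $W$ be the ball, and let $k_0=O(1)$ be its number of qubits. Let $X$ be supported in $W$ with $\|X\|=1$, and put $N_X=\operatorname{Tr}\rho^*X^\dagger X$.

The numbers $w_k|X_{jk}|^2/N_X$ form a probability distribution. Under it, $\nu=E_j-E_k$ has mean $\operatorname{Tr}\rho^*X^\dagger[H_{\theta^*},X]/N_X$. Since $\|[H_{\theta^*},X]\|\le C$, Cauchy–Schwarz bounds this mean by $C/\sqrt{N_X}$. Jensen's inequality gives
$$\|X\|_{(s)}^2=N_X\,\mathbb E\,e^{-(1/2-s)\nu}\ge N_X\,e^{-C/\sqrt{N_X}}.\tag{4.3}$$

Let $|\psi\rangle$ and $|\psi'\rangle$ be eigenvectors of the reduced state $\rho^*_W$ for its largest and smallest eigenvalues. For $X=|\psi'\rangle\langle\psi|$ we have $N_X\ge2^{-k_0}$, while $\|X\|^2_{(-1/2)}=\operatorname{Tr}\rho^*XX^\dagger$ is the smallest eigenvalue. So (4.3) yields $\rho^*_W\succeq cI$.

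Consequently $N_X\ge c$ for every $X$ of norm one supported in $W$. A second application of (4.3) finishes the proof. ∎

## 5 Filtering Algorithm for Near-Optimal Error

We describe the algorithm under an abstract assumption, which we verify in Section 7.

**Assumption 5.1 (Goodness Condition).** There are constants $0<\alpha\le1\le A$ and, for every $\theta\in\mathcal K$, a single-copy measurement $\mathcal M_\theta$ with outcome $\xi\in[-A,A]^m$. When it is applied to $\rho^*$, the following hold with $\Delta=\|\theta-\theta^*\|$.

1. $\langle\mathbb E\xi,\theta^*-\theta\rangle\ge\alpha\Delta^2$ and $\|\mathbb E\xi\|\le A\Delta$.
2. $\|\mathbb E\xi\xi^\top-\Sigma^*\|\le A(\Delta+\Delta^2)$ for a matrix $\Sigma^*$ with $|\Sigma^*_{ab}|\le Ae^{-\alpha d(a,b)}$.
3. For $h=AL^{D+1}$ and every unit vector $v$, we have $\mathbb E(|\langle v,\xi\rangle|-h)_+^2\le A(\varepsilon h^2+\Delta^2)$.

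Moreover, $\mathcal M_\theta$ can be implemented in time $\operatorname{poly}(m/\varepsilon)$, up to total variation error $\varepsilon$ on every input state.

**Theorem 5.2.** *Under Assumption 5.1, Algorithm 5.3 achieves the error, copy complexity, running time and success probability stated in Theorem 1.3.*

Let $C_1$ be a large enough constant, and let $N=\lceil C_1m\log(m/\varepsilon)/\varepsilon^2\rceil$.

> **Algorithm 5.3 (Filtering Algorithm).**
>
> **Input:** $\varepsilon$ and copies of $\sigma$. **Output:** an estimate $\hat\theta$.
>
> - Set $\theta=0$ and $\delta=\beta\sqrt m$.
> - **While** $\delta>C_1\varepsilon L^{D+1}$:
>   - Apply $\mathcal M_\theta$ to $2N$ fresh copies, and compute $\hat\mu$ as in Lemma 5.4.
>   - Replace $\theta$ by the projection of $\theta+(\alpha/A^2)\hat\mu$ onto $\mathcal K$.
>   - Replace $\delta$ by $(1-\alpha^2/(4A^2))\,\delta$.
> - Output $\theta$.

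The analysis uses the following lemma, which we prove at the end of the section.

**Lemma 5.4.** *Suppose that $\|\theta-\theta^*\|\le\delta$ and $\delta\ge C_1\varepsilon L^{D+1}$. From the $2N$ outcomes we can compute in polynomial time a vector $\hat\mu$ such that $\|\hat\mu-\mathbb E\xi\|\le\alpha\delta/4$ with probability at least $1-\varepsilon/m$. Here $\mathbb E\xi$ is the mean outcome on $\rho^*$.*

*Proof of Theorem 5.2.* We show that $\Delta\le\delta$ in every iteration. This holds at the start. By item 1,
$$\big\|\theta+\tfrac{\alpha}{A^2}\mathbb E\xi-\theta^*\big\|^2\le\big(1-\tfrac{\alpha^2}{A^2}\big)\Delta^2 .$$
Projection onto $\mathcal K$ does not increase the distance to $\theta^*$. So if Lemma 5.4 succeeds, the new distance is at most
$$\big(1-\tfrac{\alpha^2}{2A^2}\big)\delta+\tfrac{\alpha^2}{4A^2}\delta,$$
which is the new value of $\delta$. There are $O(\log(m/\varepsilon))$ iterations, and a union bound completes the proof. ∎

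*Proof of Lemma 5.4.* The law of an observed outcome is within total variation distance $2\varepsilon$ of the law of $\xi$. Split the outcomes into two batches of size $N$. By coupling and a Chernoff bound, each batch is a $3\varepsilon$-corruption of i.i.d. copies of $\xi$, except with probability $e^{-c\varepsilon N}$. We use the filter in the form of Lemma A.1.

*Case $\delta\ge\varepsilon^{1/4}$.* By item 2 and the Schur test, $y=\xi/(C(1+\delta))$ has covariance at most $I$. Lemma A.1 with $h=\eta=1$ estimates $\mathbb E\xi$ up to error
$$O(\sqrt\varepsilon(1+\delta))=O(\varepsilon^{1/4}\delta).$$
This is at most $\alpha\delta/4$ for small $\varepsilon$.

*Case $\delta<\varepsilon^{1/4}$.* If $d(a,b)\le CL$, let $\hat\Sigma_{ab}$ be the average of $\xi_a\xi_b$ over the first batch. Set the other entries to zero.

Outcomes are bounded. So by Hoeffding's inequality and item 2, with probability $1-(\varepsilon/m)^2$ all retained entries are within $O(\varepsilon+\delta)$ of those of $\Sigma^*$. The remaining entries of $\Sigma^*$ have absolute row sums $O(\varepsilon)$. Together with items 1 and 2, this gives
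$$\|\hat\Sigma-\operatorname{Cov}\xi\|\lesssim(\varepsilon+\delta)L^D .$$
In particular, $\frac12I\preceq I+\hat\Sigma\preceq CI$ for small $\varepsilon$.

Condition on the first batch. Transform each point of the second batch to
$$y=(I+\hat\Sigma)^{-1/2}(\xi+\xi'),$$
where $\xi'\in\{\pm1\}^m$ is a fresh uniform vector. For clean points, $\|\operatorname{Cov}y-I\|\lesssim(\varepsilon+\delta)L^D$. Items 1 and 3, with Hoeffding's inequality for $\xi'$, give for every unit vector $v$
$$\mathbb E(|\langle v,y-\mathbb Ey\rangle|-4h)_+^2\lesssim\varepsilon h^2+\delta^2.$$

Lemma A.1 therefore applies with threshold $4h$ and $\eta=C(\varepsilon h^2+\delta L^D)\le1$. Multiplying its output by $(I+\hat\Sigma)^{1/2}$ estimates $\mathbb E\xi$ up to error
$$O\big(\varepsilon L^{D+1}+\sqrt{\varepsilon\delta L^D}\big)=O\big(\delta/\sqrt{C_1}\big).$$
This is at most $\alpha\delta/4$ when $C_1$ is large. ∎

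## 6 Locality of the Transformed Observables

We need two structural facts. The first splits $S_a$ into local layers that depend smoothly on $\theta$.

**Lemma 6.1.** *There are constants $C_0,\gamma>0$ and Hermitian operators $O_{a,r}(\theta)$, for $r=0,1,2,\dots$, with $S_a(\theta)=\sum_rO_{a,r}(\theta)$ and the following properties.*

1. *$O_{a,r}(\theta)$ is supported in the ball $\Lambda_{a,r}$ of radius $2r+R$ around $a$.*
2. *$\|O_{a,r}(\theta)\|\le C_0e^{-2\gamma r}$.*
3. *For all unit vectors $v$ and all $\theta,\theta'\in\mathcal K$,*
$$\sum_{a,r}|v_a|\,e^{\gamma r}\,\|O_{a,r}(\theta)-O_{a,r}(\theta')\|\lesssim\|\theta-\theta'\|.\tag{6.1}$$

*Proof.* Expanding $\tilde B$ gives
$$S_{a,B}(\theta)=\iint k(u,u')\,B(u)[P_a,B(u')]\,du\,du'+\text{adjoint},$$
where $k(u,u')=\int g(t)\varphi(u-t+\frac i2)\varphi(u'-t)\,dt$ does not depend on $\theta$. We have
$$|k(u,u')|\lesssim\int e^{-\pi|t|-|u-t|-|u'-t|}\,dt\lesssim e^{-|u|-|u'|}.\tag{6.2}$$

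Let $\partial_b$ be the derivative in $\theta_b$. Duhamel's formula reads
$$\partial_bB(u)=i\int_0^u[P_b(u'),B(u)]\,du'.$$
With Fact 3.1 it gives $\|\partial_bB(u)\|\lesssim|u|\min\{1,e^{C|u|-d(b,B)}\}$. Applying it twice gives $\|\partial_b^2B(u)\|\lesssim u^2$. Also,
$$\int(1+|u|)\,e^{-|u|}\min\{1,e^{C|u|-\ell}\}\,du\lesssim e^{-c\ell}.$$
Combining these bounds with (6.2) and Fact 3.1, we obtain, uniformly on $\mathcal K$,
$$\|S_{a,B}\|\lesssim e^{-cd(a,B)},\qquad\|\partial_bS_{a,B}\|\lesssim e^{-cd(b,B)},\qquad\|\partial_b^2S_{a,B}\|\lesssim1.\tag{6.3}$$

Let $\theta^{a,r}\in\mathcal K$ be obtained from $\theta$ by setting $\theta_b=0$ whenever $d(a,b)>2r$. Define
$$S_a^{(r)}(\theta)=\sum_{B:\,d(a,B)\le r}S_{a,B}(\theta^{a,r}),\qquad O_{a,r}=S_a^{(r)}-S_a^{(r-1)},\qquad S_a^{(-1)}=0 .$$
Property 1 is immediate.

By the first bound in (6.3), the omitted operators $B$ contribute $O(e^{-cr})$ to $S_a$. Every retained $B$ is at distance more than $r$ from every coefficient set to zero. So the second bound shows that zeroing these coefficients also costs $O(e^{-cr})$. Hence $\|S_a-S_a^{(r)}\|\lesssim e^{-cr}$ and $\|O_{a,r}\|\lesssim e^{-cr}$.

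The third bound gives $\|\partial_b^2O_{a,r}\|\lesssim(1+r)^D$. From any point of $\mathcal K$ we can move coordinate $b$ by any amount $x\le\beta$ in at least one direction. Taylor's formula then yields
$$\|\partial_bO_{a,r}\|\lesssim e^{-cr}/x+x(1+r)^D .$$
Take $x=\beta e^{-cr/2}$. For suitable $C_0$ and $\gamma$, both $\|O_{a,r}\|$ and $\|\partial_bO_{a,r}\|$ are then at most $C_0e^{-2\gamma r}$.

Finally, $\partial_bO_{a,r}=0$ unless $d(a,b)\le2r$. So the left-hand side of (6.1) is at most
$$\sum_rC_0e^{-\gamma r}\sum_{d(a,b)\le2r}|v_a|\,|\theta_b-\theta_b'|\lesssim\sum_re^{-\gamma r}(1+r)^D\,\|\theta-\theta'\|.\qquad∎$$

The second fact takes the place of decay of correlations.

**Lemma 6.2.** *We have $\operatorname{Tr}\rho^*S_a(\theta^*)=0$. If the support of $Y$ is at distance at least $\ell$ from $a$, then*
$$|\operatorname{Tr}\rho^*S_a(\theta^*)Y|\lesssim e^{-c\ell}\|Y\| .$$

*Proof.* By (4.1) and cyclicity of the trace,
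$$\operatorname{Tr}\rho^*S_{a,B}(\theta^*)Y=\int g(t)\,\operatorname{Tr}\rho^*[P_a,\tilde B(t)]\,[Y,\tilde B(t+\tfrac i2)]\,dt .$$
This vanishes for $Y=I$. In general, expand both smoothed operators. The resulting kernel obeys (6.2), so Fact 3.1 bounds the expression by
$$Ce^{-cd(a,B)}\,e^{-cd(B,\operatorname{supp}Y)}\,\|Y\|.$$
The two distances add up to at least $\ell$. Summing over $B$ proves the claim with a smaller $c$. ∎

## 7 Measuring the Transformed Observables

We now construct $\mathcal M_\theta$. Call a pair $(a,r)$ a *layer*. A different layer $(b,r')$ *blocks* it if $r'\ge r$ and $\Lambda_{b,r'}$ meets $\Lambda_{a,r}$. For each $r'$ there are $O((1+r')^D)$ such layers.

Set $q_r=q_0e^{-\gamma r}$. Choose the constant $q_0\le1/2$ so that the values $q_{r'}$ of the blockers of any layer sum to at most $1/2$. Let $\kappa_r=2C_0e^{-2\gamma r}$.

> **Measurement $\mathcal M_\theta$.**
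>
> - Activate each layer $(a,r)$ independently with probability $q_r$.
> - Select the active layers that have no active blocker. Let $\chi_{a,r}$ indicate selection, and let $\pi_{a,r}=\mathbb E\chi_{a,r}\in[q_r/2,q_r]$.
> - For each selected layer, perform the two-outcome measurement $\frac12(I\pm O_{a,r}(\theta)/\kappa_r)$. Call its result $o_{a,r}\in\{\pm1\}$.
> - Output $\xi_a=\sum_r\chi_{a,r}\,\kappa_r\,o_{a,r}/\pi_{a,r}$.

Almost surely, finitely many layers are active. Selected layers have disjoint regions, so the measurement is well defined, and each $a$ has at most one selected layer. Thus $|\xi_a|\lesssim1$. On $\rho^*$ we have $\mathbb E\xi=\mu(\theta)$.

**Theorem 7.1.** *The measurements $\mathcal M_\theta$ satisfy Assumption 5.1.*

Together with Theorem 5.2, this proves Theorem 1.3.

For a unit vector $v$, consider the random operators
$$M_a(\theta)=\sum_r\frac{\chi_{a,r}}{\pi_{a,r}}\,O_{a,r}(\theta),\qquad T_\theta=\sum_av_aM_a(\theta).$$
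We have $\mathbb EM_a(\theta)=S_a(\theta)$ and $\|M_a(\theta)\|\lesssim1$. For a fixed selection and a fixed $\theta$, the $M_a(\theta)$ commute. By (6.1), for every selection,
$$\|T_\theta-T_{\theta^*}\|\lesssim\Delta.\tag{7.1}$$
The heart of the argument is the following moment bound at the true parameter.

**Lemma 7.2.** *Let $M_a=M_a(\theta^*)$ and $p\ge2$. If one of the terms $a_1,\dots,a_p$ is at distance at least $\ell$ from all the others, then*
$$|\mathbb E\operatorname{Tr}\rho^*M_{a_1}\cdots M_{a_p}|\le C^pe^{-c\ell}.\tag{7.2}$$
*Consequently, $\mathbb E\operatorname{Tr}\rho^*T_{\theta^*}^p\le(Cp^{D+1})^p$ for every even $p$.*

*Proof of Theorem 7.1.* The implementation is given in Lemma B.2. We check the three items.

*Item 1.* The first half is Theorem 4.1. The second half follows from $\mu(\theta^*)=0$ and (7.1), because $\langle v,\mu(\theta)\rangle=\mathbb E\operatorname{Tr}\rho^*T_\theta$.

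*Item 2.* The outcome $o_{a,r}$ can be generated by measuring $O_{a,r}(\theta)$ projectively and then tossing a coin whose mean is the observed eigenvalue divided by $\kappa_r$. Hence $\langle v,\xi\rangle=Z+W$, where $Z$ is the result of measuring $T_\theta$. Given the selection and the eigenvalues, $W$ is a sum of independent centered variables bounded by $C|v_a|$. So $W$ is $O(1)$-sub-Gaussian, and
$$\mathbb E\langle v,\xi\rangle^2=\mathbb E\operatorname{Tr}\rho^*T_\theta^2+\sum_{a,r}\frac{v_a^2}{\pi_{a,r}}\big(\kappa_r^2-\operatorname{Tr}\rho^*O_{a,r}(\theta)^2\big).$$

The map $T\mapsto(\mathbb E\operatorname{Tr}\rho^*T^2)^{1/2}$ is a seminorm on random Hermitian operators. Its value at $T_{\theta^*}$ is $O(1)$ by Lemma 7.2. By (7.1), the first term therefore changes by $O(\Delta+\Delta^2)$ between $\theta^*$ and $\theta$. By (6.1), the second term changes by $O(\Delta)$.

Let $\Sigma^*$ be the second moment matrix of $\xi$ at $\theta=\theta^*$. For $a\ne b$ we have $\Sigma^*_{ab}=\mathbb E\operatorname{Tr}\rho^*M_aM_b$, which decays exponentially by (7.2). The diagonal entries are bounded. This proves item 2.

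*Item 3.* Fix a smooth function $\psi$ supported in $[-2,2]$, with $\psi(x)=x$ on $[-1,1]$ and $0\le\psi(x)/x\le1$. For $h_0>0$ let $f(x)=x-h_0\psi(x/h_0)$. Then
$$(|x|-2h_0)_+\le|f(x)|\le|x|\,\mathbf 1[|x|>h_0].$$
Write $\psi$ as a Fourier integral and use $\|e^{iuT}-e^{iuT'}\|\le|u|\,\|T-T'\|$. This shows that $\|f(T)-f(T')\|\lesssim\|T-T'\|$ for Hermitian $T,T'$, uniformly in $h_0$.

Let $p$ be the least even integer with $p\ge L$. Take $h_0=eCp^{D+1}$, with $C\ge1$ as in Lemma 7.2. Then
$$\mathbb E\operatorname{Tr}\rho^*f(T_{\theta^*})^2\le h_0^{2-p}(Cp^{D+1})^p\le\varepsilon h_0^2 .$$
By (7.1) and the triangle inequality for the seminorm,
$$\mathbb E(|Z|-2h_0)_+^2\le\mathbb E\operatorname{Tr}\rho^*f(T_\theta)^2\lesssim\varepsilon h_0^2+\Delta^2 .$$
Also $\mathbb E(|W|-h_0)_+^2\lesssim\varepsilon$. Item 3 follows once $A$ is large enough that $h\ge3h_0$. ∎

It remains to prove the moment bound.

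*Proof of Lemma 7.2.* The $M_a$ commute, so we may assume that $a_1$ is the isolated term. We may also assume $\ell\ge20R$, since otherwise (7.2) follows from $\|M_a\|\lesssim1$.

Let $\ell'=\ell/20$. For $r\le\ell'$, let $\chi'_{a,r}$ indicate that $(a,r)$ is active and has no active blocker $(b,r')$ with $r'\le\ell'$. Put
$$M_a'=\sum_{r\le\ell'}\frac{\chi'_{a,r}}{\pi_{a,r}}\,O_{a,r}(\theta^*).$$
For $r\le\ell'$, the indicators $\chi_{a,r}$ and $\chi'_{a,r}$ differ only if a blocker with $r'>\ell'$ is active. This has probability $O(e^{-c\ell})$. Together with Lemma 6.1, we get
$$\|M_a'\|\lesssim1,\qquad\mathbb E\|M_a-M_a'\|\lesssim e^{-c\ell}.$$
So replacing every $M_{a_i}$ by $M'_{a_i}$ changes the expectation in (7.2) by at most $C^pe^{-c\ell}$.

The operator $M'_a$ is supported within distance $2\ell'+R$ of $a$. It depends only on the coins of layers $(b,r')$ with $d(a,b)\le4\ell'+2R<\ell/2$. Therefore $M'_{a_1}$ is independent of the other factors, and
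$$\mathbb E\operatorname{Tr}\rho^*M'_{a_1}\cdots M'_{a_p}=\operatorname{Tr}\rho^*(\mathbb EM'_{a_1})\,Y,\qquad Y=\mathbb E\,M'_{a_2}\cdots M'_{a_p}.$$
Here $\|Y\|\le C^p$, and the support of $Y$ is at distance at least $\ell/2$ from $a_1$. Moreover $\|\mathbb EM'_{a_1}-S_{a_1}(\theta^*)\|\lesssim e^{-c\ell}$. Lemma 6.2 now gives (7.2).

For the consequence, let $d_i=\min_{k\ne i}d(a_i,a_k)$. Taking $\ell=\max_id_i$ bounds the mixed moment by $C^p\prod_ie^{-cd_i/p}$. Let $G_{ab}=e^{-cd(a,b)/p}$. Then
$$\mathbb E\operatorname{Tr}\rho^*T_{\theta^*}^p\le C^p\sum_{\phi}\ \sum_{a_1,\dots,a_p}\ \prod_{i=1}^p|v_{a_i}|\,G_{a_ia_{\phi(i)}},$$
where $\phi$ ranges over the at most $p^p$ maps $[p]\to[p]$ without fixed points.

The graph with edges $\{i,\phi(i)\}$ has no isolated vertex. Keep a spanning tree of each component, and bound the remaining factors $G$ by one. The inner sum then factorizes over the trees.

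By the Schur test, the row sums and the norm of $G$ are at most $Cp^D$. In a tree with $k\ge2$ vertices, fix one edge and use $|v_a|\le1$ at the other $k-2$ vertices. Summing out these vertices from the leaves inwards gives at most
$$(Cp^D)^{k-2}\sum_{a,b}|v_a|\,G_{ab}\,|v_b|\le(Cp^D)^{k-1}.$$
Each $\phi$ thus contributes at most $(Cp^D)^p$, and the claim follows. ∎

## 8 Agnostic Tomography

*Proof of Theorem 1.4.* Let $x=\hat\theta-\theta^*$. For small $\varepsilon$, Theorem 1.3 gives $\|x\|\le1$. Let $\Phi(u)=\log\operatorname{Tr}e^{-H_{\theta^*+ux}}$.

By Duhamel's formula,
$$\Phi''(u)=\int_{-1/2}^{1/2}\|H_x-\langle H_x\rangle I\|_{(s)}^2\,ds,$$
where the mean and the norms are taken in $\rho_{\theta^*+ux}$. By (4.2), this is at most the variance of $H_x$ in that state. Hence $\Phi''(u)\le\Gamma\|x\|^2$ for $u\in[0,1]$.

The two relative entropies between $\rho_{\hat\theta}$ and $\rho^*$ sum to $\Phi'(1)-\Phi'(0)$. By the quantum Pinsker inequality, each is at least $\frac12\|\rho_{\hat\theta}-\rho^*\|_1^2$. So $\|\rho_{\hat\theta}-\rho^*\|_1\le\sqrt\Gamma\,\|x\|$, and the triangle inequality gives the stated bound.

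It remains to bound $\Gamma$ in the two special cases. In both, the clustering bound
$$|\operatorname{Tr}\rho_\theta P_aP_b-\operatorname{Tr}\rho_\theta P_a\operatorname{Tr}\rho_\theta P_b|\lesssim e^{-cd(a,b)}$$
holds uniformly in $\theta\in\mathcal K$ and in the size of the system. For small $\beta$ this is proved in [KGK+14]. For $D=1$ and any $\beta$ it goes back to [Ara69]; see [KK25] for finite chains without translation invariance. The Schur test gives $\Gamma=O(1)$. ∎

## A Concentration Bounds

**Lemma A.1.** *Let $h\ge1$ and $0<\eta\le1$. Let $y\in\mathbb R^m$ be a random vector with $\|y\|\lesssim\sqrt m$ and $\|\operatorname{Cov}y-I\|\le\eta$. Suppose that*
$$\mathbb E(|\langle v,y-\mathbb Ey\rangle|-h)_+^2\le\eta$$
*for all unit vectors $v$. Given a $3\varepsilon$-corruption of $N\ge Cm\log(m/\varepsilon)/\varepsilon^2$ independent copies of $y$, the algorithm of Fact 3.2 finds $\mathbb Ey$ up to error $O(\varepsilon h+\sqrt{\varepsilon\eta})$ with probability at least $1-(\varepsilon/m)^2$.*

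*Proof.* For the analysis assume $\mathbb Ey=0$. By the matrix and vector Bernstein inequalities, the mean and second moment matrix of the clean sample are within $\varepsilon$ of their expectations.

The function $F(x)=x^2-(|x|-h)_+^2$ is twice the Huber penalty. It is $2h$-Lipschitz and vanishes at zero. By symmetrization and contraction,
$$\sup_{\|v\|=1}\big|\operatorname{avg}F(\langle v,y\rangle)-\mathbb EF(\langle v,y\rangle)\big|$$
has expectation $O(h\sqrt{m/N})$. Changing one sample changes it by $O(h\sqrt m/N)$. By McDiarmid's inequality it is at most $\varepsilon h$. All these events hold together with probability at least $1-(\varepsilon/m)^2$.

On this event, $\operatorname{avg}(|\langle v,y\rangle|-h)_+^2\le\eta+2\varepsilon h$ for all unit $v$. So for every set $U$ of $O(\varepsilon N)$ samples,
$$\frac1N\sum_{y\in U}\langle v,y\rangle^2\lesssim\varepsilon h^2+\eta,\qquad\frac1N\sum_{y\in U}|\langle v,y\rangle|\lesssim\varepsilon h+\sqrt{\varepsilon\eta},$$
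where the second bound follows from the first by Cauchy–Schwarz. Removing $U$ and renormalizing shows that the clean sample is $(3C\varepsilon,O(\varepsilon h+\sqrt{\varepsilon\eta}))$-stable. Fact 3.2 applies. ∎

## B Quantum Circuit Toolkit

A *block encoding* of $X$ is a unitary $U$ on the system and some ancillas with $\langle0|U|0\rangle=X$.

**Fact B.1.** *The following can be done, also in controlled form, up to operator norm error $\eta$.*

1. *For $\theta\in\mathcal K$, implement $e^{iuH_\theta}$ with $\operatorname{poly}(m,|u|,1/\eta)$ gates on the support of $H_\theta$ [Llo96].*
2. *Given circuits for $U_1,\dots,U_k$ and coefficients $c_j$, block encode $\sum_jc_jU_j/\sum_j|c_j|$ with overhead $\operatorname{poly}(k,\log(1/\eta))$ [GSLW19].*
3. *Given a block encoding of $X$ and $K\ge1$ with $\|KX\|\le3/4$, block encode $KX$ with $O(K\log(K/\eta))$ calls to it and its inverse [GSLW19].*

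**Lemma B.2.** *The measurement $\mathcal M_\theta$ can be implemented up to total variation error $\varepsilon$ in time $\operatorname{poly}(m/\varepsilon)$, by circuits acting on ancillas and on disjoint regions of diameter $O(\log(m/\varepsilon))$.*

*Proof.* Choose $r_{\max}$ with $e^{\gamma r_{\max}}=O(m/\varepsilon)$ and $m\sum_{r>r_{\max}}q_r\le\varepsilon/2$. Never activate the layers with $r>r_{\max}$. This changes the law of the outcome by at most $\varepsilon/2$. The numbers $\pi_{a,r}$ are kept unchanged. They are explicit, geometrically convergent products.

Consider a selected layer. We have $1/\kappa_r=O((m/\varepsilon)^2)$. The operator $O_{a,r}(\theta)$ is a sum of $O((1+r)^D)$ integrals of unitaries against smooth, exponentially decaying kernels. These unitaries are products of Pauli strings and time evolutions inside $\Lambda_{a,r}$, and they are Lipschitz in the time variables with polynomially bounded constants.

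Truncating and discretizing the integrals therefore expresses $O_{a,r}(\theta)$, to any inverse polynomial accuracy, as a combination of polynomially many such unitaries with polynomially bounded coefficients. Since $\|O_{a,r}(\theta)\|\le\kappa_r/2$, Fact B.1 gives a block encoding of $O_{a,r}(\theta)/\kappa_r$ to any inverse polynomial accuracy.

The Hadamard test of this block encoding realizes the measurement $\frac12(I\pm O_{a,r}(\theta)/\kappa_r)$ to the same accuracy. At most $m$ layers are selected, so accuracy $\varepsilon/(2m)$ for each suffices. ∎
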